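\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Auctions without commitment beyond matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An auction is credible if the auctioneer cannot profit from any deviation that the bidders are unable to detect. Credible auctions that earn good revenue and never expose a bidder to a loss are known for a single item and for matroids. For general feasibility constraints, no constant guarantee was known.

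We obtain such a guarantee for every downward-closed single-parameter environment with independent values. We start from an observation of Mehta and Perlroth on target-CPA bidding: if the bidder fixes the price per unit, the auctioneer can safely be left to choose the volume. We give a deterministic sealed-bid auction that is credible, Bayesian incentive compatible and ex-post individually rational, and that earns $1/4$ of the optimal revenue. It pays rebates to bidders. Given a public random draw, we remove the rebates and earn $1/24$ of the optimum while charging only winners. Neither auction uses cryptography.

We then prove that the standard truthful formats have no such guarantee. There are instances with $n$ i.i.d.\ bidders in which every clock auction, however adaptive, loses a factor $\Omega(\log n/\log\log n)$ in both revenue and welfare. This settles in the negative whether Bayesian clock auctions admit a constant approximation. It also shows that the $O(\log\log M)$ bound of Feldman, Gkatzelis, Gravin and Schoepflin, for $M$ maximal feasible sets, is tight up to a factor $O(\log\log\log M)$.
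\end{abstract}

{\small\noindent\textbf{Keywords:} Credible mechanisms, Target bidding, Clock auctions, Revenue maximization}

\section{Introduction}

Bidders in an online auction rarely see more than their own allocation and their own bill. An auctioneer can then depart from the announced rules without being noticed, for instance by inventing a competing bid. \citet{AL} call an auction \emph{credible} if no such departure is profitable. For one item and symmetric bidders, they show that the first-price auction and the ascending auction are credible and optimal.

Many markets are not of this kind. Ads of different sizes share a page, spectrum licenses interfere, and buyers want bundles. The known credible auctions do not carry over to such constraints. The analysis of first-price auctions extends to matroids \citep{HHT}, but not to general constraints \citep{DK}. The cryptographic auction of \citet{FW} is credible for matroids and for no other constraint \citep{GZ}. One can always ask each bidder to pay her expected bill in advance, but she then pays even when she receives nothing. \emph{Can an auctioneer without commitment earn a constant fraction of the optimal revenue under every feasibility constraint, without ever leaving a bidder with a loss?}

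A natural candidate is the clock auction of \citet{MS}, which generalizes the ascending auction. \citet{FGGS} show that clock auctions approximate the optimal welfare within $O(\log\log M)$, where $M$ is the number of maximal feasible sets. Their work leaves open whether a constant is possible.

We answer the first question positively and the second negatively. The positive answer builds on \citet{MP}, who study why advertisers use the target cost-per-acquisition (tCPA) format. Under tCPA the bill is the target times the number of conversions. Once the target is submitted, the auctioneer can earn more only by delivering more, and with one bidder this yields a credible equilibrium. We use the format as a design tool. We let the auctioneer re-optimize freely, and we choose the targets that bidders may submit.
\medskip

\noindent{\bf Model:} There are $n$ bidders with independent private values per unit of service, and an arbitrary downward-closed set of feasible allocations (Sec.~\ref{sec:model}). Each bidder sends one sealed message and observes only her own outcome. The benchmark $\OPT$ is the revenue of Myerson's auction under full commitment.
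\medskip

\noindent{\bf Results:} We begin in Sec.~\ref{sec:rebate} with the simpler case in which the auctioneer may pay rebates. A deterministic credible auction then earns $\OPT/4$ (Theorem~\ref{th:rebate}), and another one is exactly efficient (Corollary~\ref{cor:eff}). Both are Bayesian incentive compatible and ex-post individually rational. No regularity is assumed.

In Sec.~\ref{sec:winner} we forbid rebates, so that losers neither pay nor receive money. With a public random draw after the bids, a credible auction earns $\OPT/24$ (Theorem~\ref{th:winner}).

In Sec.~\ref{sec:clock} we show that clock auctions can lose a factor $\Omega(\log n/\log\log n)$ in revenue and in welfare (Theorem~\ref{th:clock}). The bound holds for randomized, fully adaptive auctions that know the prior. The same revenue loss applies to sealed-bid auctions that are credible, strategy-proof and charge only winners (Corollary~\ref{cor:sp}).
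\medskip

\noindent{\bf Intuition:} Under target bidding the auctioneer maximizes the sum of targets times volumes, whereas Myerson's auction uses virtual values in place of targets. We offer each bidder a ladder of targets along which the posted-price revenue falls geometrically. On such a ladder the two objectives agree up to a constant. Each bidder must still receive her information rent. A rebate that depends only on her own bid pays this rent without affecting the auctioneer's choice.

Without rebates we pay the rent in kind, through rounds in which service is free. This is affordable only if a bidder's volume grows quickly as she climbs the ladder, and that growth depends on everyone else's ladder. We obtain it for all bidders at once by maximizing a single potential function.

A clock auction can learn that a value is high only by raising the price, which drives away the bidder if her value is low. In our instance, the identity of the high-value winners determines which low-value bidders can be served with them. By the time the auction knows whom it should have kept, they have left.

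\begin{remark}[On the scope of the results]
Our guarantees hold at the truthful equilibrium, and we make no claim about other equilibria or about running time. The constants are not optimized. Theorem~\ref{th:rebate} uses rebates and Theorem~\ref{th:winner} uses a public draw. We do not know whether a constant is possible with neither.
\end{remark}

\subsection{Related Work}

The definition of credibility is due to \citet{AL}. They observe that a credible sealed bid specifies one payment for winning and one for losing, and the auction of Sec.~\ref{sec:rebate} has this form. Lemma~\ref{lem:credible} is the many-bidder version of their argument for first-price auctions and of the argument of \citet{MP} for tCPA. Our contribution is the revenue guarantee. \citet{DFLSV} give a credible and approximately optimal auction for additive bidders, which is all-pay and hence not ex-post individually rational. \citet{FW}, \citet{EFW} and \citet{GZ} obtain exact optimality from cryptographic commitments, for one item or a matroid. \citet{Loven} study credibility under polymatroid constraints.

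A second line of work studies simple auctions with commitment. \citet{HR} show that welfare maximization with monopoly reserves is a $2$-approximation in downward-closed environments under monotone hazard rates. Grouping values into a few levels is a standard device \citep{MR}, and so are transfers that depend only on an agent's own report \citep{AGV}. \citet{HT} design nearly optimal winner-pays-bid auctions for general constraints. Their auctioneer must commit to an allocation that need not maximize the sum of the bids.

The third line concerns clock auctions. The lower bounds of \citet{DGR} and \citet{CGS} apply to deterministic auctions without a prior. \citet{FGGS} bypass them using either a prior or randomization. To our knowledge, no superconstant lower bound was known for general clock auctions in either model, and Theorem~\ref{th:clock} applies to both. A bound of $\Omega(\log n/\log\log n)$ is known for sequential posted prices \citep{BIK,CHMS}. It relies on accepting bidders irrevocably, which a clock auction need not do.

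\section{Model}\label{sec:model}

Bidder $i\in[n]$ has a private value $v_i$ per unit. Values are independent, and $v_i$ has a known distribution with finite support $V_i\subset\R_+$, where $\max V_i>0$. Her utility from volume $x_i$ and payment $\pi_i$ is $v_ix_i-\pi_i$. We write $Q_i(p)=\P[v_i\ge p]$ and $R_i(p)=pQ_i(p)$. The vector of volumes must lie in a set $X$.

\begin{assumption}\label{as:down}
The set $X\subset\R_+^n$ is nonempty and compact. Setting a coordinate of a point of $X$ to zero gives a point of $X$.
\end{assumption}

This covers every downward-closed set system, where $X\subseteq\{0,1\}^n$. It also covers ad markets in which $x_i$ counts conversions over many queries.

For $z\in\R_+^n$ let $W(z)=\max_{x\in X}\langle z,x\rangle$. Fix a maximizer $x^*(z)$ such that $x_i^*(z)=0$ whenever $z_i=0$.

Let $\OPT$ be the largest expected revenue of a Bayesian incentive compatible (BIC) and interim individually rational mechanism. We use the theorem of \citet{Myerson}, in the finite-support form of \citet{Elkind}. If $\phi_i$ is the positive part of bidder $i$'s ironed virtual value, then
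\begin{equation}\label{eq:myerson}
\OPT=\E[W(\phi_1,\dots,\phi_n)],\qquad
\E[(\phi_i-\theta)^+]=\max_{p\in V_i}\,(p-\theta)^+Q_i(p)\quad\text{for all }\theta\ge0.
\end{equation}
The second identity is the theorem for one bidder and a seller with cost $\theta$. The next lemma, proved in Appendix~\ref{app:model}, is our only use of virtual values in the positive results.

\begin{lemma}\label{lem:bench}
Let $Z_1,\dots,Z_n\ge0$ be independent with finite supports, and let $\alpha\in(0,1]$. If $\E[Z_i\mathbf 1\{Z_i\ge p\}]\ge\alpha R_i(p)$ for every $i$ and every positive $p\in V_i$, then $\E[W(Z)]\ge\alpha\,\OPT$.
\end{lemma}

\subsection{Auction formats}

A \emph{sealed-bid auction} maps reports $v$ and a public draw $\omega$ to volumes $x(v,\omega)\in X$ and payments $\pi(v,\omega)$. The draw has finite support and is independent of the values. The auction is \emph{deterministic} if there is no draw. It is \emph{ex-post individually rational} (ex-post IR) if $\pi_i\le v_ix_i$ always. It is \emph{winner-paying} if $\pi_i\ge0$ always and $\pi_i=0$ whenever $x_i=0$. It is \emph{strategy-proof} if truthful reporting is optimal for every $v_{-i}$ and $\omega$. We compare the following two formats.
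\medskip

\noindent{\bf Target auctions:} These are sealed-bid auctions in which $(v_i,\omega)$ alone determines a target $T_i\ge0$ and a rebate $r_i\ge0$ for bidder $i$. The volumes maximize $\langle T,x\rangle$ over $X$, with any tie-breaking rule, and bidder $i$ pays $T_ix_i-r_i$.
\medskip

\noindent{\bf Clock auctions:} Here $X\subseteq\{0,1\}^n$. All bidders start active at price zero. At each step the auctioneer picks an active bidder and raises her price. She stays if her value is at least the new price, and otherwise leaves for good. After finitely many steps, the auctioneer serves a feasible set of active bidders at their current prices. Its choices may be random and may depend on the prior and on all earlier answers.

\subsection{Credibility}

A sealed-bid auction runs in four stages.
\begin{enumerate}
\item[(S1)] {\em Rules:} the auctioneer publishes $(x,\pi)$.
\item[(S2)] {\em Reports:} each bidder privately sends her report.
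\item[(S3)] {\em Draw:} $\omega$, if any, is revealed to everyone. The auctioneer cannot influence it.
\item[(S4)] {\em Outcome:} the auctioneer chooses volumes $\hat x(v,\omega)\in X$ and payments $\hat\pi(v,\omega)$. Bidder $i$ sees only $(\hat x_i,\hat\pi_i)$.
\end{enumerate}

\begin{definition}
The rule $(\hat x,\hat\pi)$ is \emph{safe} if for all $v$, $\omega$ and $i$ there is a profile $v'_{-i}$ such that $(\hat x_i,\hat\pi_i)(v,\omega)=(x_i,\pi_i)(v_i,v'_{-i},\omega)$. The auction is \emph{credible} if no safe rule has higher expected revenue than $(x,\pi)$.
\end{definition}

Without a draw, this is the definition of \citet{AL} for sealed bids.

\begin{lemma}\label{lem:credible}
Every target auction is credible. If $T_i\le v_i$ always, it is also ex-post IR.
\end{lemma}
\begin{proof}
Since $T_i$ and $r_i$ do not depend on $v_{-i}$, a safe rule must charge $\hat\pi_i=T_i\hat x_i-r_i$. Its revenue is therefore at most $W(T)-\sum_ir_i$, which is what the announced rule earns. A truthful bidder's utility is $(v_i-T_i)x_i+r_i$.
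\end{proof}

\section{Target auctions with rebates}\label{sec:rebate}

Lemma~\ref{lem:credible} takes care of the auctioneer. This section deals with the bidders' incentives and with the revenue, using tools that we reuse in Sec.~\ref{sec:winner}.

\subsection{Incentives}

A \emph{ladder} for bidder $i$ is a sequence $0=a_0<a_1<\dots<a_K$ with $a_1,\dots,a_K\in V_i$. The \emph{rung} of a report $v_i$ is the largest $k$ with $a_k\le v_i$. When the bidder is clear, we write $Q_k=Q_i(a_k)$ and $R_k=R_i(a_k)$, with $Q_{K+1}=R_{K+1}=0$.

\begin{lemma}\label{lem:ic}
Suppose that, against truthful opponents, a report with rung $k$ gives bidder $i$ expected volume $Y_k$ and expected payment $P_k$. Suppose that $Y_0=P_0=0$ and that, for $k\ge1$,
\[
Y_k\ge Y_{k-1},\qquad P_k-P_{k-1}=a_k(Y_k-Y_{k-1}).
\]
Then truthful reporting is optimal for her, and her expected payment is $\sum_{k=1}^K(R_k-R_{k+1})Y_k$.
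\end{lemma}
\begin{proof}
Her utility from rung $k$ is $\sum_{j=1}^k(v_i-a_j)(Y_j-Y_{j-1})$, which is maximized at the rung of $v_i$. Her expected payment is $\sum_{j=1}^KQ_ja_j(Y_j-Y_{j-1})$. Summation by parts gives the formula.
\end{proof}

Suppose that the other bidders' targets form a random vector $Z_{-i}$. Define
\[
y(z)=\E[x_i^*(z,Z_{-i})],\qquad g(z)=\E[W(z,Z_{-i})-W(0,Z_{-i})].
\]
Then $y(0)=g(0)=0$ and $g\ge0$. The allocation chosen at target $z$ remains feasible at target $z'$, so
\begin{equation}\label{eq:subgrad}
g(z')\ge g(z)+(z'-z)\,y(z)\qquad\text{for all }z,z'\ge0.
\end{equation}
Adding \eqref{eq:subgrad} to the same inequality with $z$ and $z'$ exchanged shows that $y$ is nondecreasing.

\begin{proposition}\label{prop:rebate}
Fix a ladder for each bidder, and let $Z_i$ be $v_i$ rounded down to her ladder. There is a deterministic, credible, BIC and ex-post IR auction with allocation $x^*(Z)$. If $R_{k+1}\le\delta R_k$ for every bidder and every $k\ge1$, where $\delta\le1$, its revenue is at least $(1-\delta)\E[W(Z)]$.
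\end{proposition}
\begin{proof}
Give a report with rung $k$ the target $a_k$ and the rebate $\sum_{j<k}(a_{j+1}-a_j)y(a_j)$. Then $Y_k=y(a_k)$ is nondecreasing, and
\[
P_k-P_{k-1}=a_kY_k-a_{k-1}Y_{k-1}-(a_k-a_{k-1})Y_{k-1}=a_k(Y_k-Y_{k-1}).
\]
Lemmas~\ref{lem:credible} and~\ref{lem:ic} give the first claim. Bidder $i$'s expected payment is at least
\[
(1-\delta)\sum_kR_ky(a_k)\ge(1-\delta)\sum_k\P[Z_i=a_k]\,a_ky(a_k)=(1-\delta)\E[Z_ix_i^*(Z)].
\]
Summing over $i$ gives the second.
\end{proof}

Placing every positive value on the ladder gives $Z=v$.

\begin{corollary}\label{cor:eff}
Some deterministic, credible, BIC and ex-post IR auction always maximizes welfare.
\end{corollary}

\subsection{Revenue}

\begin{lemma}\label{lem:ladder}
For every $\kappa>1$, each bidder has a ladder such that (i) $R_{k+1}\le R_k/\kappa$ for all $k\ge1$, and (ii) for every positive $p\in V_i$ there is a rung $k$ with $a_k\ge p$ and $R_k\ge R_i(p)/\kappa$.
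\end{lemma}
\begin{proof}
Build the ladder downward from $\max V_i$. If $a$ is the last point chosen, choose next the largest $p\in V_i$ with $p<a$ and $R_i(p)\ge\kappa R_i(a)$. Stop when there is none. This gives (i). For (ii), take the lowest rung with $a_k\ge p$. Either $p=a_k$, or $p$ was passed over and so $R_i(p)<\kappa R_k$.
\end{proof}

\begin{theorem}\label{th:rebate}
Under Assumption~\ref{as:down}, there is a deterministic sealed-bid auction that is credible, BIC and ex-post IR, and whose expected revenue is at least $\OPT/4$.
\end{theorem}
\begin{proof}
Use the ladders of Lemma~\ref{lem:ladder} with $\kappa=2$. For $p$ and $k$ as in (ii), we have $\E[Z_i\mathbf 1\{Z_i\ge p\}]\ge R_k\ge R_i(p)/2$. Lemma~\ref{lem:bench} gives $\E[W(Z)]\ge\OPT/2$. Apply Proposition~\ref{prop:rebate} with $\delta=1/2$.
\end{proof}

\begin{remark}
Exact optimality is impossible, even for one item. Let $v_1\in\{3,6\}$ with probabilities $3/4$ and $1/4$, and let $v_2$ be uniform on $\{0,5/2\}$. Type $3$ has virtual value $2$. An optimal auction therefore serves bidder $2$ at $(3,5/2)$ and bidder $1$ elsewhere, and it leaves no rent to types $3$ and $5/2$. Under ex-post IR, these types pay their value when they win and nothing when they lose. Selling to bidder $1$ at $(3,5/2)$ is then safe and more profitable.
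\end{remark}

\section{Target auctions in which only winners pay}\label{sec:winner}

The auction of Theorem~\ref{th:rebate} may pay a bidder who receives nothing. We now replace the rebates by free service. The difficulty is that free service, unlike money, has to be feasible.

\begin{theorem}\label{th:winner}
Under Assumption~\ref{as:down}, there is a sealed-bid auction with a public draw that is credible, BIC, ex-post IR and winner-paying, and whose expected revenue is at least $\OPT/24$.
\end{theorem}

\begin{proof}
Start from the ladders of Lemma~\ref{lem:ladder} with $\kappa=4$. A \emph{subladder} is obtained by deleting any set of positive rungs. After renumbering, it still satisfies $R_{k+1}\le R_k/4$. To a subladder $a_1<\dots<a_K$ we associate a random variable that equals $a_k$ with probability
\[
m_k=\frac{R_k-2R_{k+1}}{a_k}\qquad(1\le k\le K),
\]
and equals $0$ otherwise. Since $R_{k+1}\le R_k/4$ and $R_{k+1}\ge a_kQ_{k+1}$,
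\begin{equation}\label{eq:mass}
Q_k/2\le m_k\le Q_k-Q_{k+1}.
\end{equation}
In particular, the $m_k$ sum to at most one.

Choose one subladder per bidder so as to maximize $\Phi=\E[W(Z)]$, where $Z_1,\dots,Z_n$ are the associated variables, taken independent. The proof has five steps.
\medskip

\noindent{\bf Step 1.} We show that $\Phi\ge\OPT/6$. Consider the choice that deletes nothing. For $p$ and $k$ as in Lemma~\ref{lem:ladder}(ii), the associated variable satisfies
\[
\E[Z_i\mathbf 1\{Z_i\ge p\}]\ge\sum_{j\ge k}(R_j-2R_{j+1})=R_k-\sum_{j>k}R_j\ge\frac23R_k\ge\frac16R_i(p).
\]
By Lemma~\ref{lem:bench} this choice has value at least $\OPT/6$, and so does the maximizer.
\medskip

\noindent{\bf Step 2.} From now on, rungs refer to the maximizing subladders. Fix a bidder $i$, and define $y$ and $g$ from $Z_{-i}$ as in Sec.~\ref{sec:rebate}. Let $\gamma_k=g(a_k)/a_k\ge0$. We claim that
\begin{equation}\label{eq:growth}
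\sum_{j=1}^{k-1}\gamma_j\le\gamma_k\le y(a_k).
\end{equation}
The second inequality is \eqref{eq:subgrad} with $z=a_k$ and $z'=0$. For the first, write
\[
\Phi=\E[W(0,Z_{-i})]+\sum_{k=1}^K(R_k-2R_{k+1})\gamma_k.
\]
Deleting a rung $k\ge2$ changes $\Phi$ by
\[
2(R_k-R_{k+1})\gamma_{k-1}-(R_k-2R_{k+1})\gamma_k,
\]
which is at most zero by maximality. Since $0<R_k-2R_{k+1}\le R_k-R_{k+1}$, we get $\gamma_k\ge2\gamma_{k-1}$. The claim follows.
\medskip

\noindent{\bf Step 3.} We generate $Z_i$ from the bidder's report. Let
\[
\sigma_k=\frac{m_k}{Q_k-\sum_{j>k}m_j}.
\]
By \eqref{eq:mass} the denominator lies between $m_k$ and $Q_k$, so $\sigma_k\in[1/2,1]$. The draw declares rung $k\ge1$ \emph{open} with probability $\sigma_k$, independently across rungs and bidders. Rung $0$ is always open. The \emph{offer} of a report with rung $k$ is $a_j$, where $j$ is the highest open rung with $j\le k$.

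A truthful bidder's offer equals $a_k$ with probability $m_k$, by downward induction on $k$. Indeed, consider the event that her rung is at least $k$ and her offer is at most $a_k$. It has probability $Q_k-\sum_{j>k}m_j$, and it is independent of whether rung $k$ is open. Her offer is $a_k$ exactly when this event occurs and rung $k$ is open. We may therefore identify the vector of truthful offers with $Z$.

Let $Z^{(k)}$ be the offer of a report with rung $k$. Put $A_k=\E[y(Z^{(k)})]$ and $B_k=\E[Z^{(k)}y(Z^{(k)})]$. These are her expected volume and payment when offers are used as targets. We have $A_0=B_0=0$ and
\begin{equation}\label{eq:AB}
A_k=\sigma_ky(a_k)+(1-\sigma_k)A_{k-1},\qquad B_k=\sigma_ka_ky(a_k)+(1-\sigma_k)B_{k-1}.
\end{equation}
Since $y$ is nondecreasing, $A_k\ge A_{k-1}$.
\medskip

\noindent{\bf Step 4.} We bound the free volume needed to make the bidder truthful. Define $d_k$ by
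\begin{equation}\label{eq:d}
B_k-B_{k-1}=a_k(A_k-A_{k-1}+d_k),
\end{equation}
and let $D_k=d_1+\dots+d_k$, with $D_0=0$. By \eqref{eq:AB},
\[
a_kd_k=\sigma_k(a_kA_{k-1}-B_{k-1})=\sigma_k\,\E\big[(a_k-Z^{(k-1)})\,y(Z^{(k-1)})\big].
\]
For $z\le a_k$, inequality \eqref{eq:subgrad} gives $0\le(a_k-z)y(z)\le g(a_k)$. Hence $0\le d_k\le\sigma_k\gamma_k$. Using \eqref{eq:growth}, then $\sigma_k\ge1/2$, and then \eqref{eq:AB}, we obtain
\begin{equation}\label{eq:free}
0\le D_k\le(\sigma_k+1)\gamma_k\le3\sigma_ky(a_k)\le3A_k.
\end{equation}

\noindent{\bf Step 5.} We define the auction. Let $z$ be the vector of offers. Independently of the open rungs, the draw selects one of two rounds.
\begin{itemize}
\item \emph{Paid round}, with probability $1/4$. The targets are $z$ and the allocation is $x^*(z)$.
\item \emph{Free round}, with probability $3/4$. All targets are zero. A bidder $i$ with rung $k$ receives $x_i^*(z)$ with probability $D_k/(3A_k)$, and otherwise receives nothing. We read $0/0$ as $0$. These independent coins are part of the draw.
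\end{itemize}
The probabilities are valid by \eqref{eq:free}. The free allocation is feasible by Assumption~\ref{as:down}, and it maximizes $\langle T,x\rangle$ because $T=0$. So this is a target auction with no rebates and with $T_i\le v_i$. It is winner-paying, and by Lemma~\ref{lem:credible} it is credible and ex-post IR.

A report with rung $k$ gives expected volume $Y_k=(A_k+D_k)/4$ and expected payment $P_k=B_k/4$. The sequence $Y_k$ is nondecreasing, and \eqref{eq:d} says that $P_k-P_{k-1}=a_k(Y_k-Y_{k-1})$. By Lemma~\ref{lem:ic} the auction is BIC. Its revenue is $\Phi/4$, which is at least $\OPT/24$ by Step~1.
\end{proof}

\section{The cost of truthful formats}\label{sec:clock}

We now show that clock auctions cannot match these guarantees, even with full commitment.

\begin{theorem}\label{th:clock}
For every sufficiently large integer $L$, there is a downward-closed set system on $n=L^{8L-2}$ bidders with i.i.d.\ values such that
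\begin{itemize}
\item[(i)] $\OPT$ and the optimal expected welfare are both at least $L/3$;
\item[(ii)] every clock auction has expected welfare, and hence expected revenue, at most $5$.
\end{itemize}
\end{theorem}

Here $L=\Theta(\log n/\log\log n)$. There are $M\le2^n$ maximal feasible sets, so the gap is also $\Omega(\log\log M/\log\log\log M)$.

\subsection{The instance}

Set $\eps=L^{-1}$, $\rho=L^{-2}$ and $\lambda=L^{-8}$. For $d=1,\dots,L$, let
\[
s_d=L^{6d},\qquad n_d=L^{8L-2d},\qquad w_d=1/s_d,\qquad q_d=\lambda^{L-d}.
\]
Values lie in $\{w_1>\dots>w_L\}$, with $\P[v_i\ge w_d]=q_d$. We will use the identities
\[
n_1=n,\qquad n_L=s_L,\qquad n_{d+1}=\rho n_d,\qquad n_dq_d=s_d,\qquad s_{d+1}=(\rho/\lambda)s_d.
\]
They imply that the posted-price revenue satisfies $q_dw_d=\rho\,q_{d+1}w_{d+1}$.

The feasible sets come from a rooted tree with depths $1,\dots,L$. A node $u$ of depth $d$ carries a \emph{pool} $G(u)$ of $n_d$ bidders, and the pool of the root is $[n]$. If $d<L$, then $u$ has one child $u'$ for every subset of $G(u)$ of size $s_d$. We call this subset the \emph{label} $S(u')$. The child's pool $G(u')$ is a subset of $G(u)$, to be fixed in Lemma~\ref{lem:pools}.

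For a path $u_1,\dots,u_L$ from the root to a leaf, write $G_d=G(u_d)$. Write $S_d=S(u_{d+1})$ for $d<L$, and let $S_L=G_L$ and $G_{L+1}=\emptyset$. Thus $S_d\subseteq G_d$ and $|S_d|=s_d$. \emph{A set of bidders is feasible if it is contained in $S_1\cup\dots\cup S_L$ for some path.}

Let $N_d$ be the number of nodes of depth $d$. For large $L$,
\begin{equation}\label{eq:count}
\sum_{j<d}s_j\le 2s_d/L^6,\qquad N_d\le n^{2s_d/L^6}\le\exp(s_d/L^4).
\end{equation}

We choose the pools so that no set of bidders can avoid many of them.

\begin{definition}
A \emph{state} is a tuple $O=(O_1,\dots,O_{L-1})$ of subsets of $[n]$. The edge from a node $u$ of depth $d$ to its child $u'$ is \emph{unbalanced} in $O$ if
\[
|O_d\cap G(u)|\le2s_d/\lambda\qquad\text{and}\qquad|O_d\cap G(u')|<\rho\,|O_d\cap G(u)|-\eps s_{d+1}.
\]
A non-root node is \emph{sheltered} in $O$ if the edge into it, or some edge below it, is unbalanced.
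\end{definition}

\begin{lemma}\label{lem:pools}
The pools can be chosen so that, in every state, every node has at most $nL$ sheltered children.
\end{lemma}

We fix such pools. This lemma and the next are proved in Appendix~\ref{app:clock}.

\subsection{The lower bound}

Call a clock auction \emph{stepwise} if it is deterministic, starts every bidder at price $w_L$, and only raises a price from some $w_{d+1}$ to $w_d$. It makes at most $nL$ offers. Given the past, each offer is accepted with probability $q_d/q_{d+1}=\lambda$.

Let $O_d(t)$ be the set of bidders who have been offered $w_d$ in the first $t$ steps, and let $O(t)$ be the resulting state. Let $A_d(t)$ be the set of those who have accepted $w_d$, with $A_L(t)=[n]$. Let $H_d=\{i:v_i\ge w_d\}$. For $d<L$,
\[
A_d(t)\subseteq O_d(t)\subseteq A_{d+1}(t)\subseteq H_{d+1}.
\]

\begin{lemma}\label{lem:events}
For every stepwise auction, the following all hold with probability at least $1-e^{-L^3}$.
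\begin{itemize}
\item[(E1)] Every node $u$ of depth $d$ satisfies $s_d/2\le|H_d\cap G(u)|\le2s_d$. If $d<L$, it also satisfies $|H_{d+1}\cap G(u)|\le2s_d/\lambda$.
\item[(E2)] For every node $u$ of depth $d<L$ and every $t$, we have $|A_d(t)\cap G(u)|\le\lambda|O_d(t)\cap G(u)|+\eps s_d$.
\item[(E3)] For every $t$ and every node $u'$ of depth $d+1$ that is sheltered in $O(t)$, fewer than $\eps s_d$ members of $S(u')\cup G(u')$ accept $w_d$ after step $t$.
\end{itemize}
\end{lemma}

Property (E3) is what controls adaptivity. The auction can shelter a few branches of the tree, but the high-value bidders that it finds later will not fit those branches.

\begin{proof}[Proof of Theorem~\ref{th:clock}]
We prove (i) in Step~1 and (ii) in the remaining steps.
\medskip

\noindent{\bf Step 1.} Under (E1) we can walk down the tree, choosing each $S_d$ to contain at least $s_d/2$ members of $H_d$. By \eqref{eq:count}, at most $2s_d/L^6$ of them lie in earlier sets. Each depth therefore adds welfare at least $1/2-2/L^6$, and $\E[W(v)]\ge(1-o(1))L/2$. Apply Proposition~\ref{prop:rebate} with every value on the ladder and $\delta=\rho$. It gives $\OPT\ge(1-\rho)\E[W(v)]\ge L/3$.
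\medskip

\noindent{\bf Step 2.} We reduce (ii) to the revenue of stepwise auctions. Given a clock auction, fix its randomness, round each price up to the support, and split each increase into single steps. An offer above $w_1$ is simulated by never serving that bidder. The resulting stepwise auction can serve the same winners.

Conditional on all answers, a winner with final price $w_d$ has expected value
\[
\E[v_i\mid v_i\ge w_d]\le\frac1{q_d}\sum_{j\le d}q_jw_j\le\frac{w_d}{1-\rho}.
\]
So it suffices to show that every stepwise auction has expected revenue at most $4+o(1)$. Revenue never exceeds $n$, and $ne^{-L^3}=o(1)$. We may therefore assume (E1)--(E3).
\medskip

\noindent{\bf Step 3.} Fix a path $u_1,\dots,u_L$ whose sets $S_1,\dots,S_L$ cover the winners. Let $C_d$ be the set of winners in $S_d\cup G_{d+1}$ whose final price is $w_d$, and let $c_d=|C_d|/s_d$. Note that $C_d\subseteq G_d$. Any other winner with price $w_d$ lies in $S_1\cup\dots\cup S_{d-1}$, because $S_j\subseteq G_{d+1}$ for $j>d$. By \eqref{eq:count}, the revenue is at most
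\[
\sum_{d=1}^Lc_d+2/L^5.
\]

\noindent{\bf Step 4.} For each $d$ we find a time $\tau_d$ such that
\begin{itemize}
\item[(a)] at least $(c_d-\eps)s_d$ members of $C_d$ lie in $A_d(\tau_d)$;
\item[(b)] if $d<L$, the node $u_{d+1}$ is not sheltered in $O(\tau_d)$.
\end{itemize}
If $d=L$ or $c_d<\eps$, take $\tau_d=0$. Then (a) is immediate, and (b) holds because no edge is unbalanced in the empty state. Otherwise, take a time at which exactly $\eps s_d$ members of $C_d$ have yet to accept $w_d$. Such a time exists because $\eps s_d$ is an integer and acceptances occur one at a time. This gives (a). Those $\eps s_d$ bidders lie in $S(u_{d+1})\cup G(u_{d+1})$ and accept later, so (E3) gives (b).
\medskip

\noindent{\bf Step 5.} Let $t_d=\max_{j\le d}\tau_j$ and $z_d=|A_d(t_d)\cap G_d|/s_d$. By (a), $z_1\ge c_1-\eps$. We claim that
\begin{equation}\label{eq:rec}
z_{d+1}\ge z_d+c_{d+1}-3\eps\qquad\text{for }d<L.
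\end{equation}
We have $t_d=\tau_j$ for some $j\le d$. By (b), $u_{j+1}$ is not sheltered in $O(t_d)$, so the edge from $u_d$ to $u_{d+1}$ is not unbalanced. By (E1), $|O_d(t_d)\cap G_d|\le2s_d/\lambda$. Therefore
\[
|O_d(t_d)\cap G_{d+1}|\ge\rho\,|O_d(t_d)\cap G_d|-\eps s_{d+1}\ge\frac\rho\lambda(z_d-\eps)s_d-\eps s_{d+1}=(z_d-2\eps)s_{d+1},
\]
where the second inequality is (E2). All these bidders lie in $A_{d+1}(t_{d+1})\cap G_{d+1}$. By (a), so do at least $(c_{d+1}-\eps)s_{d+1}$ members of $C_{d+1}$. The two groups are disjoint, since a winner with final price $w_{d+1}$ is never offered $w_d$. This proves \eqref{eq:rec}.

Finally, $z_L=|G_L|/s_L=1$. Summing \eqref{eq:rec} gives $\sum_dc_d\le1+3L\eps=4$. Steps~2 and~3 now give (ii).
\end{proof}

The same instance shows that Theorem~\ref{th:winner} cannot be strengthened to strategy-proofness.

\begin{corollary}\label{cor:sp}
In the instance of Theorem~\ref{th:clock}, every sealed-bid auction that is credible, strategy-proof, ex-post IR and winner-paying has expected revenue at most $5$, even with a public draw.
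\end{corollary}
\begin{proof}
Fix $\omega$. A type $v_i$ pays the same amount whenever she wins, since otherwise always charging her the largest such amount would be safe and profitable. If $v_i$ wins against $v_{-i}$, then by strategy-proofness and ex-post IR every higher type wins against $v_{-i}$ and pays the same. So all winning types of bidder $i$ pay one price $p_i(\omega)$, and their values are at least this price. The revenue is thus at most that of the clock auction that offers each $p_i(\omega)$ once and serves the most profitable feasible set of bidders who stay.
\end{proof}

\section{Conclusion}

In every downward-closed single-parameter environment, an auctioneer without commitment can earn a constant fraction of the optimal revenue with one round of sealed bids and ex-post IR payments. It suffices to let bidders fix their price per unit, and to pay their rents in a way that does not affect the auctioneer's choice of volumes. Clock auctions admit no constant guarantee, for revenue or for welfare. Two questions remain. One is whether rebates and the public draw can both be avoided. The other is the remaining factor $\log\log\log M$ between the upper and lower bounds for clock auctions.

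\begin{thebibliography}{99}
\small
\bibitem[Akbarpour and Li(2020)]{AL} M.~Akbarpour and S.~Li. Credible auctions: A trilemma. \emph{Econometrica} 88(2), 2020.
\bibitem[Babaioff et~al.(2007)]{BIK} M.~Babaioff, N.~Immorlica, and R.~Kleinberg. Matroids, secretary problems, and online mechanisms. \emph{SODA}, 2007.
\bibitem[Chawla et~al.(2010)]{CHMS} S.~Chawla, J.~Hartline, D.~Malec, and B.~Sivan. Multi-parameter mechanism design and sequential posted pricing. \emph{STOC}, 2010.
\bibitem[Christodoulou et~al.(2022)]{CGS} G.~Christodoulou, V.~Gkatzelis, and D.~Schoepflin. Optimal deterministic clock auctions and beyond. \emph{ITCS}, 2022.
\bibitem[Daskalakis et~al.(2020)]{DFLSV} C.~Daskalakis, M.~Fishelson, B.~Lucier, V.~Syrgkanis, and S.~Velusamy. Simple, credible, and approximately-optimal auctions. \emph{EC}, 2020. arXiv:2002.06702.
\bibitem[d'Aspremont and G\'erard-Varet(1979)]{AGV} C.~d'Aspremont and L.-A.~G\'erard-Varet. Incentives and incomplete information. \emph{Journal of Public Economics} 11(1), 1979.
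\bibitem[D\"utting et~al.(2017)]{DGR} P.~D\"utting, V.~Gkatzelis, and T.~Roughgarden. The performance of deferred-acceptance auctions. \emph{Mathematics of Operations Research} 42(4), 2017.
\bibitem[D\"utting and Kesselheim(2015)]{DK} P.~D\"utting and T.~Kesselheim. Algorithms against anarchy: Understanding non-truthful mechanisms. \emph{EC}, 2015.
\bibitem[Elkind(2007)]{Elkind} E.~Elkind. Designing and learning optimal finite support auctions. \emph{SODA}, 2007.
\bibitem[Essaidi et~al.(2022)]{EFW} M.~Essaidi, M.~V.~X.~Ferreira, and S.~M.~Weinberg. Credible, strategyproof, optimal, and bounded expected-round single-item auctions for all distributions. \emph{ITCS}, 2022.
\bibitem[Feldman et~al.(2022)]{FGGS} M.~Feldman, V.~Gkatzelis, N.~Gravin, and D.~Schoepflin. Bayesian and randomized clock auctions. \emph{EC}, 2022.
\bibitem[Ferreira and Weinberg(2020)]{FW} M.~V.~X.~Ferreira and S.~M.~Weinberg. Credible, truthful, and two-round (optimal) auctions via cryptographic commitments. \emph{EC}, 2020.
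\bibitem[Ganesh and Zhang(2025)]{GZ} A.~Ganesh and Q.~Zhang. Truthful, credible, and optimal auctions for matroids via blockchains and commitments. \emph{EC}, 2025.
\bibitem[Hartline et~al.(2014)]{HHT} J.~Hartline, D.~Hoy, and S.~Taggart. Price of anarchy for auction revenue. \emph{EC}, 2014.
\bibitem[Hartline and Roughgarden(2009)]{HR} J.~Hartline and T.~Roughgarden. Simple versus optimal mechanisms. \emph{EC}, 2009.
\bibitem[Hartline and Taggart(2019)]{HT} J.~Hartline and S.~Taggart. Sample complexity for non-truthful mechanisms. \emph{EC}, 2019.
\bibitem[Hoeffding(1963)]{Hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{Journal of the American Statistical Association} 58, 1963.
\bibitem[Lov\'en et~al.(2026)]{Loven} L.~Lov\'en, S.~Gujar, K.~Timperi, H.~Mehmood, P.~K.~Donta, S.~Tarkoma, and S.~Dustdar. Credibility trilemma in polymatroidal service markets. arXiv:2605.26604, 2026.
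\bibitem[Mehta and Perlroth(2023)]{MP} A.~Mehta and A.~Perlroth. Auctions without commitment in the auto-bidding world. arXiv preprint, 2023.
\bibitem[Milgrom and Segal(2020)]{MS} P.~Milgrom and I.~Segal. Clock auctions and radio spectrum reallocation. \emph{Journal of Political Economy} 128(1), 2020.
\bibitem[Morgenstern and Roughgarden(2015)]{MR} J.~Morgenstern and T.~Roughgarden. On the pseudo-dimension of nearly optimal auctions. \emph{NeurIPS}, 2015.
\bibitem[Myerson(1981)]{Myerson} R.~Myerson. Optimal auction design. \emph{Mathematics of Operations Research} 6(1), 1981.
\end{thebibliography}

\appendix

\section{Proof omitted from Section~\ref{sec:model}}\label{app:model}

\begin{proof}[Proof of Lemma~\ref{lem:bench}]
Let $\theta\ge0$, and let $p\in V_i$ with $p>\theta$. On the event $Z_i\ge p$ we have $Z_i-\alpha\theta\ge(1-\theta/p)Z_i$. Hence
\[
\E[(Z_i-\alpha\theta)^+]\ge(1-\theta/p)\,\alpha R_i(p)=\alpha(p-\theta)Q_i(p).
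\]
Maximizing over $p$ and using \eqref{eq:myerson}, we get $\E[(Z_i-\alpha\theta)^+]\ge\E[(\alpha\phi_i-\alpha\theta)^+]$ for all $\theta\ge0$.

The rest is the standard comparison in increasing convex order. On a finite subset of $\R_+$, a nondecreasing convex function $f:\R_+\to\R$ agrees with a constant plus a nonnegative combination of functions $z\mapsto(z-c)^+$ with $c\ge0$. So $\E[f(Z_i)]\ge\E[f(\alpha\phi_i)]$ for every such $f$. The function $W$ is nondecreasing and convex in each coordinate. By independence we can replace $Z_i$ by $\alpha\phi_i$ one coordinate at a time, which gives $\E[W(Z)]\ge\E[W(\alpha\phi)]=\alpha\,\OPT$.
\end{proof}

\section{Proofs omitted from Section~\ref{sec:clock}}\label{app:clock}

We use three standard bounds. If $\xi$ is binomial with mean at most $\mu$, and $b>0$, then
\[
\P[\xi\le\E\xi-b]\le e^{-b^2/(2\mu)},\qquad
\P[\xi\ge\E\xi+b]\le e^{-b^2/(2\mu+b)},\qquad
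\P[\xi\ge b]\le(e\mu/b)^b.
\]
They also hold for hypergeometric variables \citep{Hoeffding}. Throughout, $L$ is sufficiently large. Recall that $s_d\ge L^6$ and $\ln n\le8L\ln L$.

\begin{proof}[Proof of Lemma~\ref{lem:pools}]
Index the children of a node by sets of positions in its sorted pool, so that the shape of the tree does not depend on the pools. Working from the root down, let the pool of each child be an independent, uniformly random subset of its parent's pool, of the required size.

Fix a state $O$ and an edge from $u$, of depth $d$, to $u'$. Condition on $G(u)$. The edge can be unbalanced only if $|O_d\cap G(u)|\le2s_d/\lambda$. In that case $|O_d\cap G(u')|$ is hypergeometric with mean $\rho|O_d\cap G(u)|\le2s_{d+1}$. So the edge is unbalanced with probability at most $\exp(-\eps^2s_{d+1}/4)$.

Now fix a node $u$ and condition on $G(u)$. The events that its different children are sheltered are independent. By \eqref{eq:count}, their probabilities sum to at most
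\[
\sum_{d=2}^LN_d\exp\Big(-\frac{s_d}{4L^2}\Big)\le\sum_{d=2}^L\exp\Big(\frac{s_d}{L^4}-\frac{s_d}{4L^2}\Big)\le\frac18.
\]
Hence $nL$ or more of them occur with probability at most $8^{-nL}$. There are at most $2^{nL}$ states and, by \eqref{eq:count}, at most $2^n$ nodes. Since $2^{nL}\,2^n\,8^{-nL}<1$, some choice of pools works for all states and nodes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:events}]
For (E1), the two counts at a node of depth $d$ are binomial with means $s_d$ and $s_d/\lambda$. So (E1) fails with probability at most
\begin{equation}\label{eq:f1}
\sum_d3N_d\,e^{-s_d/8}.
\end{equation}

For the other two properties, recall that each offer is accepted with probability $\lambda$ given the past. Suppose that we select some of the offers, deciding on each one before its answer is seen. Then the selected answers, continued by fresh coins once they run out, form an i.i.d.\ Bernoulli$(\lambda)$ sequence.

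For (E2), fix a node $u$ of depth $d<L$, and select the offers of $w_d$ to members of $G(u)$. There are at most $n$ such offers, and under (E1) there are at most $2s_d/\lambda$. For each $m\le2s_d/\lambda$, the first $m$ terms of the sequence contain more than $\lambda m+\eps s_d$ acceptances with probability at most $\exp(-\eps^2s_d/5)$. So the probability that (E1) holds and (E2) fails is at most
\begin{equation}\label{eq:f2}
\sum_dn\,N_d\,e^{-s_d/(5L^2)}.
\end{equation}

For (E3), fix $t\le nL$ and $d<L$, and condition on the first $t$ steps. This determines the sheltered nodes of depth $d+1$. By Lemma~\ref{lem:pools} there are at most $nL\,N_d$ of them. Fix one, $u'$, and select the later offers of $w_d$ to members of $S(u')\cup G(u')$. Only members of $H_{d+1}$ receive such offers, so under (E1) there are at most $s_d+2s_{d+1}\le3s_{d+1}$ of them. The number of acceptances in the first $3s_{d+1}$ terms has mean $3\lambda s_{d+1}=3\rho s_d$. It reaches $\eps s_d$ with probability at most $(3e\rho/\eps)^{\eps s_d}\le e^{-s_d/L}$. So the probability that (E1) holds and (E3) fails is at most
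\begin{equation}\label{eq:f3}
\sum_d(nL+1)\,nL\,N_d\,e^{-s_d/L}.
\end{equation}

By \eqref{eq:count}, every term in \eqref{eq:f1}, \eqref{eq:f2} and \eqref{eq:f3} is at most $e^{-L^4/10}$. There are at most $3L$ terms, so their total is below $e^{-L^3}$.
\end{proof}

\end{document}
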